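# Threefold flips exist in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that flips exist for three-dimensional $\mathbb Q$-factorial dlt pairs over any perfect field of positive characteristic, and over mixed characteristic bases such as $\mathbb Z$. This was open in residue characteristics $2$ and $3$.

## 1. Introduction

Let $\Bbbk$ be a perfect field of characteristic $p>0$, or an excellent Dedekind domain of characteristic zero whose closed points have perfect residue fields of positive characteristic. A *threefold* is a normal integral scheme, flat and quasi-projective over $\Bbbk$, of relative dimension $3$ in the first case and $2$ in the second. Boundaries are $\mathbb Q$-divisors.

**Theorem 1.** *Let $(X,\Delta)$ be a $\mathbb Q$-factorial dlt threefold pair, and let $X\to Z$ be a $(K_X+\Delta)$-flipping contraction with $\rho(X/Z)=1$. Then the flip exists.*

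**Corollary 2.** *A projective $\mathbb Q$-factorial terminal threefold with pseudo-effective canonical divisor has a minimal model. If the canonical divisor is big, the canonical ring is finitely generated.*

**Previous results.** In characteristic zero, threefold flips are due to Mori and Shokurov [Mor, Sho]. They were constructed by Hacon–Xu and Birkar for $p>5$ [HX, Bir], and by Hacon–Witaszek for $p=5$ [HW2]. In mixed characteristic they are due to Bhatt–Ma–Patakfalvi–Schwede–Tucker–Waldron–Witaszek for $p>5$ [BMP], and to Xie–Xue for $p=5$ [XX].

For $p=2,3$ only special flips were known, notably those needed for semistable families and over $\mathbb Q$-factorial singularities [HW1, TY]. Recent work on abundance still uses the minimal model program (MMP) under the hypothesis $p>3$ [BWX]. Theorem 1 and Corollary 2 are new for $p=2,3$, in both equal and mixed characteristic. We do not address Mori fibre spaces or termination of arbitrary klt flips.

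**Method.** Egbert and Hacon [EH] lift pluricanonical sections from a special fibre to a threefold. They pass to a terminal model of the surface, discard the asymptotic fixed part, and use vanishing on the resulting surface. Our lifting argument has a similar shape, with the divisor $S$ of a pl-flip in place of the special fibre.

Together with Shokurov's saturation argument [Cor, HX], this constructs the flip when the image of $S$ has a singularity of cyclic type (§3). In the other cases a two-ray game, as in [HW2], shows that a missing flip produces another missing flip (§4). We prove that the exceptional surfaces in this process eventually become cones (§5), and that such steps can be composed (§6).

There are then two possibilities (§7). Either the normal bundle of $S$ becomes so small that vanishing on $S$ lifts a section to arbitrarily high order, or we obtain an infinite increasing sequence of log canonical thresholds. Both are impossible. The use of such thresholds to construct flips goes back to [Sho].

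## 2. Tools

A divisor and its strict transforms have the same name, and $D^\nu$ denotes normalization. Standard coefficients are the numbers $1-1/a$ with $a\ge1$ an integer. Log resolutions exist by [CP]. Until §8, all residue fields at closed points of the base are algebraically closed.

### 2.1. Threefolds

The following hold in every characteristic.

**(M1)** Let $(X,\Delta)$ be $\mathbb Q$-factorial, klt and projective over $Z$. If $L$ and $L-(K_X+\Delta)$ are nef and big over $Z$, then $L$ is semiample over $Z$ [BMP, Theorem H].

**(M2)** In a sequence of $\mathbb Q$-factorial dlt flips, the flipping loci eventually avoid the reduced boundary [BMP, Theorem 9.7].

**(M3)** Let $(U,\Delta)$ be $\mathbb Q$-factorial and dlt. Suppose $U$ is projective and birational over a $\mathbb Q$-factorial $X$, with exceptional locus in $\lfloor\Delta\rfloor$. Then its MMP over $X$ runs and terminates [HW1, Theorem 1.1; TY, Theorem 1.2].

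As shown there, dlt modifications of $\mathbb Q$-factorial pairs exist. Also, a $\mathbb Q$-factorial pair $(X,S+\Delta)$ is plt near $S$ if and only if $(S^\nu,\operatorname{Diff}(\Delta))$ is klt. When $(X,S)$ is plt, scaling $\Delta$ gives the corresponding statement for log canonicity.

A *pl-flipping contraction* is a small projective contraction $X\to Z$ with $\rho(X/Z)=1$, where $(X,S+B)$ is $\mathbb Q$-factorial and plt, $S$ is prime, and $-S$ and $-(K_X+S+B)$ are ample over $Z$.

**(M4)** Suppose pl-flips with standard coefficients exist. Then all $\mathbb Q$-factorial dlt flips exist, and every klt flipping contraction, $\mathbb Q$-factorial or not, has a relative log minimal model.

This is the reduction of Shokurov and Birkar [Bir, §6; BMP, §9]. Those references assume $p>5$ in order to have the pl-flips. The reduction itself does not use this assumption, and it is applied for $p=5$ in [HW2, XX].

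### 2.2. Surfaces

We use the following facts from [Kol, Lip, Tan1, Tan2].

**(S1)** Klt surface singularities are rational and $\mathbb Q$-factorial, and they admit plt blow-ups. Nef line bundles on their resolutions are globally generated. Inversion of adjunction holds, as does Kawamata–Viehweg vanishing for birational morphisms. The MMP runs on a projective $\mathbb Q$-factorial surface with any boundary.

Suppose $(S',\Delta)$ is lc and $-(K_{S'}+\Delta)$ is ample for a birational morphism to a surface germ $T$. Adding a general ample $\mathbb Q$-divisor and pushing forward gives an lc pair on $T$ with the same lc places.

**(S2)** Let $B=\sum(1-1/a_i)B_i$. Call a $\mathbb Q$-divisor *$B$-integral* if its coefficient along $B_i$ lies in $\frac1{a_i}\mathbb Z$ and its other coefficients are integers. If $(U,D+B)$ is plt, then $\operatorname{Diff}_D(B)$ is standard, and $B$-integral divisors restrict to $\operatorname{Diff}_D(B)$-integral divisors.

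**(S3)** Let $(U,D_1+D_2)$ be a local two-dimensional lc pair, with $D_1,D_2$ distinct prime divisors. Its class group is cyclic, of order $n$ say, and is generated by either $D_i$. We have $D_1\cdot D_2=1/n$. Consequently, if $A=aD_2+A'$ with $a\in\mathbb Q$ and $A'$ integral and not containing $D_1$, then
$$A\text{ is Cartier}\iff A\cdot D_1\in\mathbb Z .$$

### 2.3. Lifting sections

Let $U$ be normal, and proper and birational over a complete normal local domain of residue characteristic $p$. For a $\mathbb Q$-Cartier $\mathbb Q$-divisor $M$ put
$$\mathbf B^0(U,M)=\bigcap_{g:U'\to U}\operatorname{Tr}_g H^0(U',K_{U'}+\lceil g^*M\rceil)\ \subset\ H^0(U,K_U+\lceil M\rceil),$$
where $g$ runs over normal alterations. These are the $+$-stable sections of [BMP, §4] for the boundary $\lceil M\rceil-M$.

**(B1)** This module is unchanged by birational pullback of $M$, and it increases with $M$. It satisfies $H^0(\lfloor N\rfloor)\cdot\mathbf B^0(M)\subset\mathbf B^0(M+N)$. In dimension one it is all of $H^0(K_U+\lceil M\rceil)$.

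**(B2)** Suppose $U$ is regular, $M$ is semiample, and $S$ is a prime divisor not in $\{M\}$ such that $S+\{M\}$ has simple normal crossing (snc) support. Then every element of $\mathbf B^0(S,M|_S)$ is the residue of a section of $K_U+S+\lceil M\rceil$. This section can be chosen in $\mathbf B^0(U,M+\epsilon S)$ for all $0<\epsilon\le1$ [BMP, Theorem 7.2 and §4].

We apply (B2) on log resolutions without further comment.

### 2.4. Germs

A *germ* $(Z,S,B)$ is the localization of a pl-flipping contraction $X\to Z$ at a point $z$ over which it is not an isomorphism. Write $\mathfrak m$ for the maximal ideal and $Z^\circ=Z\setminus\{z\}$. The MMPs below take place over $z$, so they spread out and (M1)–(M3) apply.

By (M1), $\operatorname{Cl}(Z)_{\mathbb Q}=\mathbb QS$. Hence
$$K_Z+S+B\sim_{\mathbb Q}rS,\qquad r>0.$$
Put $\mathcal R=\bigoplus_{k\ge0}H^0(Z,kS)$, and let $t$ be the function $1$ in degree one. The flip exists exactly when $\mathcal R$ is finitely generated. It suffices that a Veronese subring of the domain $\mathcal R/t\mathcal R$ be finitely generated.

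Call the germ *good* if the flip exists. Call it *bad* if $B$ is standard and the flip does not exist. We will prove:

**Theorem 2.1.** *There are no bad germs.*

On $X$, the divisor $S$ is analytically irreducible at each point [HW3, Lemma 2.1], and it contains the connected fibre over $z$. So the normalization $T$ of $S\subset Z$ is local, and $S$ stays prime after completion. Adjunction on $X$ gives a klt pair $(S_X^\nu,B_S)$. Its pushforward $(T,B_T)$ is klt by (S1).

## 3. Germs of type A

A klt surface germ $(T,B_T)$ has *type A* if its completion carries a plt pair $(\hat T,\Gamma+B')$ with $\Gamma$ a prime divisor and $\Gamma+B'\ge B_T$.

**Lemma 3.1.** *Let $(T,B_T)$ be a complete klt surface germ.*

*(a) Let $T'\to T$ be a resolution and $M$ a nef $\mathbb Q$-divisor whose support, together with the exceptional curves, is snc. Let $G$ be an exceptional curve. If $M\cdot G\ge1$, some element of $\mathbf B^0(T',M)$ generates $K_{T'}+\lceil M\rceil$ at the generic point of $G$. If $M\cdot G\ge2$, it can also be chosen to vanish along a curve through a general point of $G$.*

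*(b) If the germ has type A and $0\ne g\in\mathcal O_T$, then $1\in\mathbf B^0(T,-K_T-B_T-\epsilon\operatorname{div}g)$ for small $\epsilon\ge0$.*

*Proof.* (a) Take a curve germ $\Gamma$ transversal to $G$ at a general point. Then $M-\Gamma$ is nef, hence semiample. Lift a generator from $\Gamma$ by (B1) and (B2). For the second assertion, first subtract another such germ from $M$.

(b) For small $\epsilon,\eta>0$ we have $B_T+\epsilon\operatorname{div}g\le(1-\eta)\Gamma+B''$ with $(T,\Gamma+B'')$ plt. Apply (B2) to the pullback of $-(K_T+\Gamma+B'')$. The different on $\Gamma$ has coefficient less than $1$, so $1\in\mathcal O_\Gamma$ lifts. The module in question therefore contains a unit. ∎

**Proposition 3.2.** *If $(T,B_T)$ has type A, the germ is good. The coefficients of $B$ need not be standard.*

*Proof.* We may complete $Z$. Choose $K_Z$ so that $L=K_Z+S+B$ does not contain $S$. Throughout, $i$ and $j$ are positive multiples of the Cartier index of $L$ on $X$.

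Let $V_j$ be the image of $H^0(Z,jL)$ in the function field of $T$. On a sufficiently high resolution $T'\to S_X^\nu$ it generates an invertible sheaf $\mathcal O(M_j)$. Write the pullback of $L$ from $X$ as $L_{T'}=K_{T'}+B_{T'}$. We claim that
$$\mathbf B^0\big(T',\tfrac jiM_i-L_{T'}\big)\subset V_j,\qquad \mathbf B^0\big(T',\tfrac{j-1}iM_i\big)\subset V_j.\tag{3.1}$$
Indeed, let $\mathcal M_i$ be the free part of $iL$ on a log resolution $U\to X$. Apply (B2) to $\frac ji\mathcal M_i-L_U$ and to $\frac{j-1}i\mathcal M_i$. Both are semiample, and both push forward to $(j-1)L$ on $Z$. The claim follows because $K_Z+S+\lceil(j-1)L\rceil=jL$.

*Passing to a terminal model.* Fix a log resolution $\pi:T_1\to T$ dominating $S_X^\nu$, such that every curve exceptional over $T_1$ has negative coefficient in $B_{T'}$. Suppose $M_j\cdot G>0$ for such a curve $G$. By Lemma 3.1(a) and (3.1) with $i=j$, some element of $V_j$ generates $M_j+\lceil-B_{T'}\rceil$ along $G$. This contradicts $V_j\subset H^0(M_j)$. So every $M_j$ is pulled back from $T_1$.

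*Discarding the asymptotic fixed part.* The $M_j$ are superadditive, and $jL_{T_1}-M_j$ is effective and $\pi$-exceptional. Thus $D=\lim M_j/j$ exists and is nef, and $M_j\le jD$.

Let $G$ be an exceptional curve with $D\cdot G>0$. Let $d$ and $b<1$ be its coefficients in $D$ and $B_{T_1}$. Lemma 3.1(a) and (3.1), with $i\to\infty$, give $jd-b\le\lfloor jd\rfloor$ for all large $j$. Hence $d$ is rational. The remaining exceptional coefficients of $D$ are determined by the equations $D\cdot G=0$. So $D$ is rational, and it is semiample by (S1).

*Lifting.* The negativity lemma gives $D\le\pi^*(K_T+B_T)$. Fix $j$ with $jD$ integral, a nonzero nonunit $g\in\mathcal O_T$, and a small $\epsilon>0$. For $i\gg0$,
$$\tfrac{j-1}iM_i\ \ge\ jD-\pi^*(K_T+B_T+\epsilon\operatorname{div}g).$$
By (3.1), (B1) and Lemma 3.1(b), $V_j=H^0(T_1,jD)$. A Veronese subring of $\mathcal R/t\mathcal R$ is therefore finitely generated. ∎

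## 4. A bad germ produces another one

### 4.1. The curve $C$

For each bad germ, fix a plt blow-up $T_C\to T$ of $(T,B_T)$, with exceptional curve $C\cong\mathbb P^1$. The different $B_C$ is standard and has degree less than $2$.

It is supported at exactly three points. To see this, recall that through each point of $C$ there is a formal curve $\Gamma$, locally containing the support of $B_T$, such that $C+\Gamma$ is lc. Suppose $B_C$ had at most two points. Raising the coefficient of one suitable $\Gamma$ to $1$ would leave the different of degree less than $2$. The germ would then have type A, contradicting Proposition 3.2.

So $B_C$ has type $(2,2,a)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Put
$$\delta=2-\deg B_C>0,\qquad \kappa=-(C^2)_{T_C}>0.$$
Two facts follow from this list.

**(C1)** The degree of a $B_C$-integral divisor lies in $\frac\delta2\mathbb Z$.

**(C2)** If $\Delta_C\ge B_C$ and $\deg\Delta_C\le2$, all coefficients of $\Delta_C$ are at most $1$. If one equals $1$, then $\Delta_C$ is supported on the three points of $B_C$, with coefficients $\frac12,\frac12,1$.

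An effective divisor on $T$ *has a fourth point* if its strict transform meets $C$ outside $B_C$.

### 4.2. The two-ray game

Consider a $\mathbb Q$-factorial $W$, projective over $Z$ and isomorphic to it over $Z^\circ$, with exactly one exceptional divisor $E$. By the negativity lemma, $S$ and $E$ form a basis of $N^1(W/Z)$. We identify $xS+yE$ with $(x,y)$.

Call $(W,S+E+\Delta)$ *simple* if it is lc and its only lc centres are $S$, $E$ and $S\cap E$, where $S\cap E$ is irreducible or empty. Flips for $K_W+S+E+\Delta$ preserve this property.

For a simple pair, adjunction to $S^\nu$ and to $E^\nu$ gives plt pairs with reduced boundary $S\cap E$. Indeed, adding a small multiple of any divisor not containing $S\cap E$ preserves log canonicity. The two resulting differents on $S\cap E$ agree.

Suppose the pair is simple and $L=K_W+S+E+\Delta$ lies in the open first quadrant. Run the $L$-MMP by rotating an ample class counterclockwise towards $L$, through an angle less than $\pi$. At a wall $(x,y)$ of the nef cone, the extremal ray $R$ has $(S\cdot R,E\cdot R)$ equal to a positive multiple of $(y,-x)$.

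**Lemma 4.1.**

1. *The contraction at each wall exists. If it is divisorial, the germ is good.*
2. *The class $-E$ is never a wall.*
3. *At a wall in the open fourth quadrant, the flip exists and makes $S$ and $E$ disjoint.*
4. *Flips at walls in the open first and third quadrants exist, and there are finitely many.*

*Proof.* (1) The closed fibre consists of $E$ and finitely many curves. By the cone theorem on $E^\nu$, the ray $R$ is spanned by a curve, so the wall is rational. Apply (M1) with the boundary $(1-\epsilon)(S+E)+\Delta$. If $E$ is contracted, then $E\cdot R<0$, so $x>0$. Then $S$ is ample on a small model of $Z$, which is the flip.

(2) If $-E$ is nef, then $E$ contains the closed fibre. A curve in $R$ also lies in $S$, so it equals $S\cap E$. But $E$ is negative on this curve, since the curve is exceptional on $S^\nu$.

(3) The contracted curve is $S\cap E$. Near its image, $\alpha S-\beta E$ is the divisor of a function $\phi$, for some $\alpha,\beta>0$. The normalized graph of $\phi$ is a small modification. On it, $\alpha S$ and $\beta E$ are disjoint and relatively ample.

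(4) In the third quadrant, $S\cdot R<0<E\cdot R$, so we have a pl-flipping contraction for $(W,S+\Delta)$. The curve $S\cap E$ meets every contracted curve. It is not itself contracted, since otherwise both $S$ and $E$ would be negative on it. By (S1), the plt pair on $S^\nu$ pushes forward to a plt pair with this curve in its reduced boundary. The germs of this contraction thus have type A. Apply Proposition 3.2 and (M2). In the first quadrant, exchange the roles of $S$ and $E$. ∎

Thus a flip can be missing only at the wall $S$.

**Definition.** A *model* of a bad germ is a $W$ as above such that:

- $(W,S+E+B)$ is simple, $S^\nu=T_C$, and $S\cap E=C$;
- $S$ is nef, and $S-\epsilon E$ is ample for small $\epsilon>0$;
- $\theta:=S\cdot C>0$.

Let $n$ be the index in (S3) at the generic point of $C$. Then
$$E\cdot C=-\frac\kappa n,\qquad (C^2)_{E^\nu}=n\theta,\qquad K_W+S+E+B\sim_{\mathbb Q}rS+r'E,\quad r'=\frac n\kappa(r\theta+\delta).\tag{4.1}$$

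Let $W\to Y$ be the contraction defined by $S$. It is small because $S|_E$ is big. The contracted curves are $E$-negative and lie in $E\setminus S$. So at each image point $y$ we obtain a germ $(\operatorname{Spec}\mathcal O_{Y,y},E,B)$ with standard coefficients. We call these germs the *children* of the model.

**Lemma 4.2.** *Every model of a bad germ has a bad child.*

*Proof.* Otherwise all steps of the game with $\Delta=B$ exist, and the game terminates. Suppose $L$ became nef on a small modification of $W$. Then $L|_{E^\nu}$ would be pseudo-effective on $W$. This is impossible, because $C$ is nef on $E^\nu$ and $L\cdot C=-\delta$. So $E$ is contracted, and the germ is good. ∎

### 4.3. Constructing models

Let $\sigma\in H^0(Z,kS)$ have a pole of order exactly $k>0$ along $S$, and put $\Sigma=\operatorname{div}\sigma+kS$. Call $\sigma$ *suitable* if $\Sigma|_T$ has a fourth point. Suitable functions exist: multiply any function with such a pole by an element of $\mathcal O_Z$ that is nonzero on $S$ and vanishes on an appropriate curve in $S$.

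Define, on $X$,
$$\mu(Z,\sigma)=\operatorname{lct}(S_X^\nu,B_S;\Sigma|_{S_X^\nu}).$$

**Lemma 4.3.** *For a bad germ and a suitable $\sigma$, the only lc place at this threshold is $C$. These thresholds, over all bad germs and suitable functions, contain no infinite strictly increasing sequence.*

*Proof.* The divisor $K_X+S+B+\mu\Sigma\sim_{\mathbb Q}(r+\mu k)S$ is anti-ample. By (S1) there is an lc pair $(T,\Delta_T)$ with the same lc places and with $\Delta_T\ge B_T+\mu\Sigma|_T$. On $T_C$ we have $\deg\operatorname{Diff}_C(\Delta_T)\le2$. The fourth point and (C2) show that $(T_C,C+\Delta_T)$ is plt. Since $(T,\Delta_T)$ is not klt, its unique lc place is $C$.

If $C$ is a curve on $S_X^\nu$, then $1/\mu\in\mathbb N$ by (S2). Otherwise, extract $C$ over $S_X^\nu$. Adjunction and (S2) give
$$\sum_P\Big(1-\frac{1-\mu b_P}{a_P}\Big)=2,$$
where $a_P\ge1$ and $b_P\ge0$ are integers, $\mu b_P<1$, and some $b_P$ is positive.

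Along an increasing sequence of thresholds, the number of nonzero terms and the $b_P$ are bounded. Pass to a subsequence with the $b_P$ constant and the $a_P$ nondecreasing. The sum then strictly increases, which is absurd. ∎

**Proposition 4.4.** *For a bad germ and a suitable $\sigma$, there is a model $W$ on which $\Sigma\not\supset C$, with the following property. If $\sigma$ has a pole along $E$, then $\mu(Z',\sigma)>\mu(Z,\sigma)$ for every child $Z'$.*

*Proof.* Put $\mu=\mu(Z,\sigma)$ and
$$\Sigma'=\operatorname{div}(\sigma+1)+kS,\qquad F=\tfrac12(\Sigma+\Sigma'),\qquad\Delta=B+\mu F.$$
The divisors $\Sigma$ and $\Sigma'$ have the same restriction to $S_X^\nu$, and they are disjoint away from $S$. By (M3), adding any one of $\mu\Sigma$, $\mu\Sigma'$, $\mu F$ to $(X,S+B)$ gives an lc pair. By convexity, $(X,S+\Delta)$ is klt away from $S$. By Lemma 4.3 it is not plt, and its lc centres other than $S$ lie over $z$.

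*Extracting $E$.* Let $c$ be the minimum of $v(S)/v(F)$ over the lc places $v\neq S$ of $(X,S+\Delta)$. It is attained on a log resolution. For small $\epsilon$, the pair
$$\big(X,(1-\epsilon)S+B+(\mu+c\epsilon)F\big)$$
is lc, and its lc places are exactly the minimizers.

Take a dlt modification of this pair. Run the MMP over $X$ with boundary $B$ plus the reduced exceptional divisor. It ends at $X$, because $(X,B)$ is $\mathbb Q$-factorial and klt. Its last step $W_0\to X$ contracts a single minimizer $E$, and $(W_0,E+B)$ is plt.

*The crepant pair $(W_0,S+E+\Delta)$ is simple.* Let $v$ be an lc place whose centre on $W_0$ is not in $S$. Then
$$v(S_X)=v(E)\operatorname{ord}_E(S_X),\qquad v(F_X)=v(E)\operatorname{ord}_E(F_X)+v(F_{W_0}).$$
Minimality of $c$ forces $v(F_{W_0})=0$. So $v$ is an lc place of $(W_0,E+B)$, and hence $v=E$.

Next, $S\cap E$ is nonempty, and its components are lc places of the adjoint pair on $S^\nu$. Thus $S\cap E=C$, and that pair is plt. Suppose there were another lc centre properly contained in $S$. Adding a small multiple of a divisor containing that centre but not $C$ would contradict (M3).

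*Running the game.* Here $L$ is the pullback of $(r+\mu k)S_X$, and $-L-\epsilon E$ is ample. By Lemma 4.1 we reach a $W$ on which $-E$ is ample. Its closed fibre is $E$, so $S^\nu=T_C$.

Suppose the next wall lay in the open fourth quadrant. After that flip, $S$ would be nef and trivial on $E$, and the germ would be good. So $S$ is nef on $W$. Likewise $S\cdot C>0$, since otherwise $S$ would contract $E$. Hence $W$ is a model.

The pair $(W,S+E+\Delta)$ is still simple. So $\Sigma\not\supset C$, and $(W,E+B+\mu F)$ is plt away from $S$. If $\sigma$ has a pole along $E$, then $F|_{E^\nu}=\Sigma|_{E^\nu}$, and adjunction gives $\mu(Z',\sigma)>\mu$. ∎

## 5. Eventually every step is conical

A *step* is a model of a bad germ together with a bad child. *Descendants* of a germ are obtained by successive steps.

Fix a step, and let $\bar E$ be the normalization of $E\subset Y$. It is a projective klt surface on which $C$ is ample. Let $\tilde E\to\bar E$ be the chosen plt blow-up at the child, with exceptional curve $C'$ and invariants $\delta',\kappa'$. On $\tilde E$ we write $B$ for the fractional part of the boundary given by adjunction.

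The curves $C$ and $C'$ are disjoint, and **every curve other than $C'$ meets $C$**. The degrees of $K_{\tilde E}+C+C'+B$ on $C$ and $C'$ are $-\delta$ and $-\delta'$.

Call the step *conical* if $\rho(\tilde E)=2$ and $\tilde E$ has a $\mathbb P^1$-fibration with sections $C,C'$ and with $B$ vertical.

### 5.1. A surface lemma

On any projective $\mathbb Q$-factorial surface, let $C+C'+\Delta$ be a boundary with $C,C'$ disjoint, and put $L=K+C+C'+\Delta$. Let $\Gamma$ be a curve meeting both $C$ and $C'$, with $\Gamma^2\le0$ and with coefficient $\gamma$ in $\Delta$. The different on $\Gamma^\nu$ has at least two points of coefficient at least $1$. Therefore
$$L\cdot\Gamma\ \ge\ -(1-\gamma)\Gamma^2\ \ge\ 0.\tag{5.1}$$

If $L\cdot\Gamma=0$, call $\Gamma$ a *bridge*. In that case the different is exactly $P+P'$, with $P\in C$ and $P'\in C'$. Thus $C+C'+\Gamma$ is lc along $\Gamma$, the surface is smooth along $\Gamma\setminus\{P,P'\}$, and $\Gamma$ meets no other component of $\Delta$. Moreover,
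$$\operatorname{coeff}_P\operatorname{Diff}_C(\Delta)=1-(1-\gamma)\,\Gamma\cdot C,\tag{5.2}$$
and similarly at $P'$.

In a conical step, every reduced fibre is a bridge for $\Delta=B$. So the ruling identifies $B_C$ with $B_{C'}$.

**Lemma 5.1.** *Let $G\ne0$ be an effective $\mathbb Q$-divisor on $\tilde E$ containing neither $C$ nor $C'$. Then*
$$G\cdot C'/\delta'\ \le\ G\cdot C/\delta .$$
*If equality holds, with common value $1/\lambda$, then $K_{\tilde E}+C+C'+B+\lambda G\equiv0$. In that case:*

- *if the step is conical, $G$ is vertical;*
- *otherwise $G$ is supported on a bridge $\Gamma$, independent of $G$, which has $\Gamma^2<0$ and coefficient $1$ in $B+\lambda G$.*

*Proof.* Suppose $G\cdot C'/\delta'\ge G\cdot C/\delta$. Put $\lambda=\delta'/(G\cdot C')$ and $\Delta=B+\lambda G$. Then $L\cdot C'=0$ and $L\cdot C\le0$. By (C2) the pair is lc along $C$. Every component of $\Delta$ meets $C$, so its coefficients are at most $1$.

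Run the $L$-MMP. Neither $C$ nor $C'$ is contracted. Each contracted curve meets $C$, so it misses $C'$ by (5.1), and its contraction strictly decreases $L\cdot C$.

The MMP cannot end with a Mori fibre space. Picard number one is excluded by $C'^2<0$. A fibration over a curve is excluded by (5.1), since both $C$ and $C'$ would be horizontal. So it ends with $L$ nef. It follows that nothing was contracted and that $L\cdot C=0$. The Hodge index theorem gives $L\equiv0$. This proves the inequality, and also the assertion for conical steps.

Suppose that no negative curve other than $C'$ meets $C'$. The $(L-C)$-MMP is then an isomorphism near $C'$. It ends with a fibration over a curve, with $C$ and $C'$ horizontal. Every fibre on $\tilde E$ has a component meeting $C'$, so every fibre is irreducible. Hence nothing was contracted and $\rho(\tilde E)=2$. For a general fibre $f$,
$$-2\le K_{\tilde E}\cdot f=-(C+C'+\Delta)\cdot f\le-2.$$
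So the step is conical.

In a non-conical step there is therefore a negative curve $\Gamma\ne C'$ meeting $C'$, and it also meets $C$. By (5.1) it is a bridge with $\gamma=1$. By (5.2) and (C2), $G$ meets $C$ only at $P$. So $G$ is supported on $\Gamma$. ∎

For $0\ne h\in\mathfrak m$, let $H$ be $\operatorname{div}h$ with its $S$-component removed. Let $l(h)$ be the degree on $C$ of the strict transform of $H|_T$, divided by $\delta$. By (C1), $l(h)\in\frac12\mathbb Z_{\ge0}$.

In a step, let $G$ be the divisor that $H$ induces on $\tilde E$, omitting $C$ and $C'$. It is nonzero, because $H$ is ample on the curves contracted by $W\to Y$. The curve $C$ is negative on $S^\nu$ and positive on $E^\nu$. So the invariant $l'(h)$ of the child satisfies
$$l'(h)=\frac{G\cdot C'}{\delta'}\le\frac{G\cdot C}\delta\le\frac{H\cdot C}\delta\le l(h).\tag{5.3}$$
If equality holds throughout, then $H\not\supset C$ on $W$.

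### 5.2. Finiteness of non-conical steps

**Proposition 5.2.** *An infinite chain of steps contains only finitely many non-conical steps.*

*Proof.* Suppose otherwise. Write $E_0=S$. Let $W_i$ be the successive models, containing $C_i=E_i\cap E_{i+1}$. The surface $\tilde E_i$ has $C=C_{i-1}$ and $C'=C_i$.

Fix $0\ne h\in\mathfrak m$. By (5.3), after discarding finitely many steps, $l(h)$ has a constant value $1/\lambda$. The equality case of Lemma 5.1 then holds at every step.

A point of coefficient one in $\operatorname{Diff}(B+\lambda H)$ occurs at each non-conical step. By (5.2) it propagates through conical steps. So on every $C_i$ this different has coefficients $\frac12,\frac12,1$. Let $P_i$ be its point of coefficient one. On $\tilde E_i$, a bridge $\Gamma_i$ joins $P_{i-1}$ to $P_i$.

There are rational numbers $a_i$ such that, on $W_i$,
$$K+E_i+E_{i+1}+B+\lambda H\sim_{\mathbb Q}N_i:=a_iE_i+a_{i+1}E_{i+1}.$$
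A single rational pluricanonical form gives all these equivalences. Since $N_i\cdot C_i=0$,
$$a_i\theta_i=a_{i+1}\kappa_i/n_i.\tag{5.4}$$
So the $a_i$ are either all zero or all nonzero.

*Case 1: all $a_i=0$.* By (C2) and inversion of adjunction on $X$, the pair $(Z,S+B+\lambda H)$ is lc. All the pairs on the $W_i$ are crepant to it. Fix a log resolution $U$.

For each $i$, after blowing up strata of the reduced boundary of $U$, both $E_i$ and $C_i$ become strata. If $C_i$ mapped to a point of $U$, it would be a toric curve, and its different would have two points of coefficient one. So $C_i$ dominates one of the finitely many one-dimensional strata of $U$.

For each such stratum, choose $h_1,h_2\in\mathfrak m$ such that $h_1/h_2$ is a unit at its generic point and is nonconstant on it. For large $i$, the invariants $l$ of all these functions have stabilized. Take such an $i$ with $\tilde E_i$ non-conical, and the pair $h_1,h_2$ belonging to the image of $C_i$.

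By Lemma 5.1, the divisor of $h_1/h_2$ on $\tilde E_i$ is supported on $C_{i-1}\cup\Gamma_i$. Its restriction to $C_i$ is then a nonconstant function whose divisor is supported at the single point $P_i$. This is impossible.

*Case 2: all $a_i\ne0$.* Let $\Lambda_i\subset\mathbb ZE_i+\mathbb ZE_{i+1}$ consist of the divisors that are Cartier at the generic point of $C_i$. It has index $n_i$. By (C1), the degree map on $C_i$ has image $e_i\delta_i\mathbb Z$ for some $e_i\in\frac12\mathbb N$. Write its kernel as $x_i\mathbb Z\,N_i$ with $x_i>0$. Computing the determinant of a basis and using (5.4) gives
$$n_i\theta_i=x_ie_i\delta_i|a_{i+1}|,\qquad \kappa_i=x_ie_i\delta_i|a_i|.\tag{5.5}$$

By Lemma 5.1, the pushforward of $N_{i-1}|_{E_i^\nu}$ to $\bar E_i$ is numerically trivial. Since $a_i\ne0$, the pushforward of $E_i|_{E_i^\nu}$ is proportional to $C_{i-1}$. By (4.1), so is $K_{\bar E_i}+C_{i-1}+B$.

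Hence on $\tilde E_i$ the class $\lambda G\equiv-(K+C_{i-1}+C_i+B)$ lies in the span of $C_{i-1}$ and $C_i$. Therefore
$$\lambda^2G^2=\frac{\delta_{i-1}^2}{n_{i-1}\theta_{i-1}}-\frac{\delta_i^2}{\kappa_i}=\frac1{|a_i|}\Big(\frac1{w_{i-1}}-\frac1{w_i}\Big),\qquad w_i:=\frac{x_ie_i}{\delta_i}.$$
So the positive numbers $w_i$ are unchanged at conical steps and strictly decrease at the others. We have $2e_i\in\mathbb N$ and $1/\delta_i\in\mathbb N$. To reach a contradiction, it suffices to show that all the $x_i$ lie in one cyclic subgroup of $\mathbb Q$.

Let $\Xi_i$ be the group of those $x\in x_i\mathbb Z$ for which $xN_i|_{C_i}$ has integral coefficient at $P_i$. This restriction has degree zero, and its other coefficients lie in $\frac12\mathbb Z$. So $2x_i\in\Xi_i$. We show that $\Xi_i=\Xi_{i-1}$.

An element $x$ of either group satisfies $xa_i\in\mathbb Z$. Given such an $x$, choose a rational function $\phi$ of order $-xa_i$ along $E_i$. The restrictions of $xN_{i-1}+\operatorname{div}\phi$ and $xN_i+\operatorname{div}\phi$ define a $\mathbb Q$-divisor $A\equiv0$ on $\tilde E_i$. Its coefficients are integral outside $C_{i-1}+C_i+B$.

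Apply (S3) first at the generic point of $C_i\subset W_i$, and then at $P_i\in\tilde E_i$. This shows that $x\in\Xi_i$ if and only if $A$ is Cartier at $P_i$. In the same way, $x\in\Xi_{i-1}$ if and only if $A$ is Cartier at $P_{i-1}$.

Suppose $A$ is Cartier at one of these two points. After adding a principal divisor, it does not contain $\Gamma_i$. Since $\Gamma_i$ is a bridge, its local intersection numbers with $A$ are integers everywhere except possibly at the other point. They sum to zero, so the remaining one is also an integer. By (S3), $A$ is Cartier at the other point too.

Thus $\Xi_i=\Xi_0$ and $x_i\in\frac12\Xi_0$ for all $i$, as required. ∎

**Corollary 5.3.** *If a bad germ exists, there is one such that every step from it, or from any of its descendants, is conical.*

*Proof.* Otherwise we could construct a chain with infinitely many non-conical steps. ∎

## 6. Composing models

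**Proposition 6.1.** *Suppose a model $W$ of $Z$ and a bad child $Z'$ form a conical step. Let $W'$ be a model of $Z'$, with exceptional divisor $E'$. Then $Z$ has a model $W''$ with exceptional divisor $E'$, with the same children as $W'$, and with $\theta(W'')<\theta(W)$.*

*Suppose also that an effective divisor on $Z$, not containing $S$, contains neither $C\subset W$ nor $C'\subset W'$ and is vertical on $\tilde E$. Then it does not contain $C\subset W''$.*

*Proof.* Every fibre of $\tilde E$ is a bridge. So any other child of $W$ corresponds to a smooth point of $\tilde E$ at which $B$ is supported on a smooth curve. Such a child has type A, so its flip exists. This flip extracts no curve on $E^\nu$. Indeed, the surface pair is terminal there, so by the negativity lemma such a curve would have negative coefficient in the different.

Glue these flips and $W'$ into a modification $\mathcal W\to Y$. It is projective, since $E-\epsilon E'$ is relatively ample. It is $\mathbb Q$-factorial, since $S,E,E'$ are $\mathbb Q$-Cartier. On $\mathcal W$ we have $E^\nu=\tilde E$. The pair $(\mathcal W,S+E+E'+B)$ is lc, with lc centres $S,E,E',C,C'$.

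Let $f$ be a general fibre of $\tilde E$. By (4.1), $K_{\mathcal W}+S+E+E'+B$ is a positive combination of $S,E,E'$, and it has degree zero on $f$. Since $S\cdot f>0$ and $E'\cdot f>0$, we get $E\cdot f<0$. Choose $b,b'>0$ such that
$$D_1=S+bE,\qquad D_2=E'+b'E$$
have degree zero on $f$.

For small $\epsilon>0$, we examine $D_1-\epsilon D_2$ on the components of the closed fibre.

- On $\tilde E$ it is numerically a positive multiple of $f$, because $\rho(\tilde E)=2$ and $D_1\cdot C'=b\,\theta(W')>0$.
- On $E'$ it is ample, because $W'$ is a model.
- On each of the finitely many remaining curves it is positive. Indeed, $S$, $E$ and $E'$ are nonnegative on such a curve, and either $S-\epsilon E$ or $E-\epsilon E'$ is positive on it. So $D_1$ is positive on it.

Also, $K_{\mathcal W}+(1-\eta)E+B$ is negative on $f$ for small $\eta>0$. Subtracting it from a large multiple of $D_1-\epsilon D_2$ gives an ample divisor. By (M1), $D_1-\epsilon D_2$ is semiample.

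It defines a morphism $\varphi:\mathcal W\to W''$ that contracts exactly the fibres of $\tilde E$. This morphism is independent of $\epsilon$, so $D_1=\varphi^*S$ and $D_2=\varphi^*E'$. Hence $W''$ is $\mathbb Q$-factorial, $\varphi$ is crepant, and $(W'',S+E'+B)$ is simple. As $\varphi$ is finite on $S$, we still have $S^\nu=T_C$.

On $W''$, the divisor $S-\epsilon E'$ is ample and $S$ is nef. Moreover,
$$0<\theta(W'')=D_1\cdot C=\theta(W)+bE\cdot C<\theta(W).$$
So $W''$ is a model. Its $S$-trivial curves are exactly the $E$-trivial curves of $W'$, and $\varphi$ is an isomorphism near them. The children are therefore the same.

Finally, a divisor as in the last assertion misses the general fibre $f$. Its image does not contain $\varphi(E)=C$. ∎

## 7. Proof of Theorem 2.1

Suppose a bad germ exists, and choose $Z$ as in Corollary 5.3. Let $\theta_*\ge0$ be the infimum of $\theta(W)$ over its models. By Lemma 4.2 and Propositions 4.4 and 6.1, models exist and the infimum is not attained.

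Choose a rational function $\psi$ with a simple pole along $S$. Write $Q=S+\operatorname{div}\psi$, computing $\operatorname{div}\psi$ on whichever threefold is under discussion. On a model, $Q|_{T_C}$ is the strict transform of $Q|_T$ plus $xC$, for some $x\in\frac1n\mathbb Z$. Let $q$ be the degree of that strict transform on $C$. It is independent of the model, and
$$\theta=q-\kappa x.\tag{7.1}$$

### 7.1. The case $\theta_*=0$

*Restriction to $S$.* For an integral divisor $A$ on a model $W$, we claim that
$$\mathcal O_W(A)/\mathcal O_W(A-S)\cong\mathcal O_{T_C}(\lfloor A|_{T_C}\rfloor).\tag{7.2}$$
We may move $A$ off $S$, and we only need surjectivity. Complete $W$ at a closed point of $S$. This point lies on $C$, so $(S^\nu,\operatorname{Diff}(0))$ has type A there. By Lemma 3.1(b) and (B1), the right side of (7.2) is contained in $\mathbf B^0(S^\nu,(A-K_W-S)|_{S^\nu})$. By (B2), it lifts to $\mathcal O_W(A)$.

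*Extension to high order.* Since $T$ is local and $\mathbb Q$-factorial, $mQ|_T$ is principal for some $m>0$. Let $s$ be a generator of $\mathcal O_T(mQ|_T)$. On each model there is an integer $j$ such that $A=mQ+jE$ satisfies $A|_{T_C}+\operatorname{div}s=0$. In particular $A\cdot C=0$.

Put $N=(A-iQ)|_{T_C}$, which has degree $-i\theta$ on $C$. By (S2), the boundary $(1-\epsilon)C+B_T-\{N\}$ is effective and klt for small $\epsilon$. If $i\theta<\delta$, then $N-(K_{T_C}+(1-\epsilon)C+B_T)$ is ample. Surface vanishing gives
$$H^1(T_C,\lfloor N\rfloor)=0\qquad\text{for } i\theta<\delta.$$
By (7.2), $s$ extends to the thickening $eS\subset W$ whenever $e\theta\le\delta$. Since $\theta$ can be arbitrarily small, for every $e$ we obtain an extension
$$\hat s\in H^0\big(Z^\circ,\mathcal O(mS)/\mathcal O((m-e)S)\big).$$

*Algebraization* (compare [Tot, Lemma 4.1]). The module $H^1(Z^\circ,\mathcal O)=H^2_{\mathfrak m}(\mathcal O_Z)$ has finite length $\ell$, because $Z$ is normal of dimension three. Take $e=(\ell+1)m$. For $1\le a\le\ell+1$, the power $\hat s^a$ defines a section of $\mathcal O(amS)/\mathcal O$ on $Z^\circ$. Let $\eta_a\in H^1(Z^\circ,\mathcal O)$ be its coboundary.

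For some $a\le \ell+1$ we have $\eta_a=\sum_{i<a}c_i\eta_i$ with $c_i\in\mathcal O_Z$. Then $\hat s^a-\sum c_i\hat s^i$ lifts to $H^0(Z,amS)$. Its leading term shows that $s^a\in\mathcal R/t\mathcal R$.

The ring $\bigoplus_kH^0(T,\lfloor kQ|_T\rfloor)$ is a finite $\mathcal O_Z[s^a]$-module, and it contains $\mathcal R/t\mathcal R$. So $\mathcal R/t\mathcal R$ is finitely generated. This contradicts the assumption that the germ is bad.

### 7.2. The case $\theta_*>0$

We construct a function that has a pole along every exceptional divisor in an infinite chain. This will contradict Lemma 4.3.

By (7.1), and because $\theta_*$ is not attained, $n\to\infty$ as $\theta\to\theta_*$. Define the lattice
$$\Lambda=\{(k,d):k\in\mathbb Z,\ d\in kq+\kappa\mathbb Z\}.$$
If $kS+jE$ is Cartier at the generic point of $C$, then $(k,(kS+jE)\cdot C)\in\Lambda$, by (7.1).

*Choosing a lattice point.* For a large integer $k_0$, put
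$$\mathcal P_\theta=\{(k,d)\in\Lambda:\ k\le k_0,\ d\ge0,\ k\theta-d<r\theta+\delta\}.$$
Choose $(k,d)\in\mathcal P_{\theta_*}$ maximizing $(k\theta_*-d,\,k)$ lexicographically. Since $(0,0)\in\mathcal P_{\theta_*}$,
$$k\theta_*-d\ge0.\tag{7.3}$$

As $k_0\to\infty$, we have $k\to\infty$. This is because we can add lattice points $(k_1,d_1)$ with $k_1,d_1>0$ for which $k_1\theta_*-d_1$ is nonnegative and arbitrarily small. Hence also $d\to\infty$. Fix $k_0$ so that $(k-r)\theta_*\ge2$ and $d\ge\kappa$.

For $\theta>\theta_*$ we have $\mathcal P_\theta\subset\mathcal P_{\theta_*}$. Thus, for every model with $\theta$ sufficiently close to $\theta_*$:

- $(k,d)$ lies in $\mathcal P_\theta$ and maximizes $k\theta-d$ there;
- $n\theta>d$.

Fix such a model $W$.

*Constructing the function.* Choose $K_W$ so that $K_W+S$ does not contain $S$. By (4.1), the divisor
$$M=kQ+r'E-(K_W+S+E+B)\sim_{\mathbb Q}(k-r)S$$
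is semiample, and $M\cdot C\ge2$. Adjunction gives
$$K_{T_C}+M|_{T_C}=kQ|_{T_C}+(r'/n-1)C-B_T.$$

Apply Lemma 3.1(a) and (B2) over the completion of $Z$. Approximate the lift modulo a high power of $\mathfrak m$, and multiply it by $\psi^k$. We obtain a suitable function
$$\sigma\in H^0\big(W,kS+\lceil r'-1\rceil E\big)$$
such that $(\sigma\psi^{-k})|_{T_C}$ has order $-\lceil kx+r'/n-1\rceil$ along $C$.

It follows that the degree on $C$ of the strict transform of $\Sigma|_T$ is the least element of $kq+\kappa\mathbb Z$ greater than $(k-r)\theta-\delta$. By maximality of $(k,d)$ and $d\ge\kappa$, this degree is $d$.

*The divisor $\Sigma\subset W$ does not contain $C$.* Write $\Sigma=\operatorname{div}\sigma+kS+jE$, so that $j<r'$. Write $\Sigma|_{E^\nu}=\frac inC+G$, with $i\ge0$ an integer and $G\not\supset C$. By (S3), $\Sigma-iS$ is Cartier at the generic point of $C$. So $(k-i,G\cdot C)\in\Lambda$. Also $G\cdot C\ge0$, and
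$$(k-i)\theta-G\cdot C=k\theta-\Sigma\cdot C=j\kappa/n<r\theta+\delta.$$
Thus $(k-i,G\cdot C)\in\mathcal P_\theta$, and maximality gives $\Sigma\cdot C\ge d$.

On the other hand, $\Sigma\cdot C=d-u\kappa$, where $u\ge0$ is the coefficient of $C$ in $\Sigma|_{T_C}$. So $u=0$, as claimed.

*Iteration.* Consider any model of $Z$ with $\theta$ at most that of the one just fixed, and with $\Sigma\not\supset C$. Then $\Sigma\cdot C=d$. The pole order of $\sigma$ along the exceptional divisor is
$$n(k\theta-d)/\kappa,$$
which is positive by (7.3).

Let $Z'$ be a bad child, and let $G$ be the divisor induced by $\Sigma$ on the ruled surface $\tilde E$, omitting $C'$. Since $B$ is vertical, $G\cdot f$ is a nonnegative integer. From $G\equiv(G\cdot f)C+(G\cdot C')f$ we get
$$d=G\cdot C\ge(G\cdot f)\,n\theta .$$
As $n\theta>d$, the divisor $G$ is vertical. The ruling identifies $B_C$ with $B_{C'}$, so the fourth point on $C$ gives a fourth point on $C'$. Hence $\sigma$ is suitable for $Z'$.

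Apply Proposition 4.4 to $(Z',\sigma)$ to obtain a model $W'$. Compose by Proposition 6.1. The result is a model $W''$ of $Z$ with smaller $\theta$, on which again $\Sigma\not\supset C$.

The preceding argument applies to $W''$. So $\sigma$ has a pole along $E'$, and it is suitable for a bad child $Z''$ of $W''$. This is also a child of $W'$, so Proposition 4.4 gives
$$\mu(Z',\sigma)<\mu(Z'',\sigma).$$
Repeating the construction with $W''$ and $Z''$ gives an infinite strictly increasing sequence of thresholds. This contradicts Lemma 4.3 and proves Theorem 2.1. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* For algebraically closed residue fields, combine Theorem 2.1 with (M4).

In general, perturb $\Delta$ so that the pair is klt, and localize $\Bbbk$. Base change to the algebraic closure in the field case, and to the completed strict henselization in the Dedekind case. The pair stays klt and the contraction stays small. By (M4) and (M1), the relative log canonical algebra is finitely generated after this base change. Finite generation descends by faithful flatness. ∎

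*Proof of Corollary 2.* Suppose $K_X$ is not nef. For $A$ ample and $\epsilon>0$ small, $K_X+\epsilon A$ is big and not nef. The cone theorem for effective pairs holds in every characteristic [Kee, Proposition 0.6; BMP, Theorem 9.9]. It gives a negative extremal ray with a big rational supporting divisor. By (M1) the ray can be contracted, and by Theorem 1 any required flip exists.

Terminal threefold flips terminate by Shokurov's difficulty argument [KM, Theorem 6.17]. That argument uses only resolution of singularities and regularity in codimension two. We therefore reach a minimal model. If $K_X$ is big, it is semiample on that model by (M1), so the canonical ring is finitely generated. ∎
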